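# A short proof of the invariance of the Gibbs measure for the three-dimensional cubic wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bringmann, Deng, Nahmod and Yue proved that the frequency-truncated cubic wave equations on $\mathbb T^3$ converge, globally in time, for almost every initial datum drawn from the Gibbs measure, and that the limit preserves this measure. We give a much shorter proof, which uses no Ansatz for the solution. We show that the truncated Gibbs measures are nearly consistent in total variation. An integration by parts then shows that two truncated flows stay close as long as their linearizations are under control. The same integration by parts controls the linearizations. The construction of the $\Phi^4_3$-measure is part of the argument.

## 1. Introduction

The subject of this article is the hyperbolic $\Phi^4_3$-model. It is the Hamiltonian system on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ with formal energy
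$$H=\int_{\mathbb T^3}\Big(\frac{(\partial_tu)^2+|\nabla u|^2+u^2}2+\frac{:\!u^4\!:}4+\infty\cdot\frac{u^2}2\Big).$$
Its Gibbs measure is formally $\mathcal Z^{-1}e^{-H}\,du\,d(\partial_tu)$. We give a new proof of the main result of [BDNY].

**Theorem 1.1 (Formal version).** *The model has global dynamics for almost every initial datum with respect to the Gibbs measure, and these dynamics preserve the measure.*

### 1.1. Earlier results

The $\Phi^4_3$-measure was constructed by Glimm and Jaffe [GJ], and by a variational method in [BG]. The use of invariant measures to globalize rough solutions is due to Bourgain [Bo]. In three dimensions, para-controlled methods were applied to quadratic wave equations in [GKO] and to Hartree nonlinearities in [Br].

The proof of Theorem 1.1 in [BDNY] represents the measure through the stochastic heat equation and expands the solution into seven components. It then estimates stochastic objects of degree up to nine, and it needs a cancellation between two divergent sextic objects. We know of no other proof. The recent article [Li] treats stronger dispersion, and [NZZ] proves uniqueness for Gibbs-dominated solutions of the Liouville equation of a Hartree model.

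### 1.2. Setting and main result

The measure on $\mathbb T^3$ has total mass one. For dyadic $N$, let $P_{\le N}$ be the projection onto frequencies $|n|_\infty\le N$, with $P_{\le N}=0$ if $N<1$. Set $P_N=P_{\le N}-P_{\le N/2}$ and $P_{>N}=1-P_{\le N}$. With all frequencies restricted to $|n|_\infty\le N$, define
$$\sigma_N=\sum_n\langle n\rangle^{-2},\qquad \gamma_N=6\sum_{n_1+n_2+n_3=0}\langle n_1\rangle^{-2}\langle n_2\rangle^{-2}\langle n_3\rangle^{-2}.$$
For $\phi=P_{\le N}\phi$, with Wick powers of variance $\sigma_N$, let
$$U_N(\phi)=\int\Big(\frac{:\!\phi^4\!:}4+\frac{\gamma_N\phi^2}2\Big),\qquad F(\phi)=P_{\le N}(:\!\phi^3\!:+\,\gamma_N\phi),\qquad V(\phi)=3:\!\phi^2\!:+\,\gamma_N.$$
Let $u_{\le N}$ solve
$$(\partial_t^2+1-\Delta)u_{\le N}=-F(P_{\le N}u_{\le N}).\tag{1.1}$$
Write $u[t]=(u(t),\langle\nabla\rangle^{-1}\partial_tu(t))$ and $\mathscr H^s=H^s\times H^s$. Let $\mathfrak g$ be the centered Gaussian measure with covariance $\mathcal C=(1-\Delta)^{-1}$, and let
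$$d\mu_{\le N}(\phi,\phi')=\mathcal Z_N^{-1}e^{-U_N(P_{\le N}\phi)}\,d\mathfrak g(\phi)\,d\mathfrak g(\phi').$$

**Theorem 1.2 (Rigorous version, [BDNY, Theorem 1.3]).** *Let $\epsilon>0$. The measures $\mu_{\le N}$ converge weakly on $\mathscr H^{-1/2-\epsilon}$ to a measure $\mu$. For $\mu$-almost every initial datum and every $T\ge1$, the solutions $u_{\le N}[t]$ of (1.1) converge in $C([-T,T];\mathscr H^{-1/2-\epsilon})$ as $N\to\infty$ dyadically. The limit satisfies $\operatorname{Law}_\mu(u[t])=\mu$ for all $t\in\mathbb R$.*

No result of [BDNY] is used below. That article also describes the random structure of the limit, which we do not recover.

### 1.3. Main ideas

All of our estimates concern finite-dimensional systems in equilibrium, and they may lose powers of $\log N$.

*Consistency of the measures.* Up to an error $K^{-c}$ in total variation, a sample at cutoff $N$ is obtained from a sample at cutoff $K$ by a random map whose derivative is close to the inclusion. The exact value of $\gamma_N$ is used only here.

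*Comparison of flows.* The classical KMS identity turns a time derivative into a Poisson bracket, and the bracket does not involve the Hamiltonian. Combined with the previous step, it shows that two truncated flows are close wherever their linearizations are moderate in $H^{1/2}\times H^{-1/2}$. The difference of the two nonlinearities is never estimated.

*The linearized flow.* The norm of the linearized flow is controlled by the Poisson brackets of $(\log N)^C$ observables. As long as this norm is moderate, the brackets are close to those at a cutoff $K=(\log N)^C$, where they are easy to bound. This closes a bootstrap.

Several ingredients are borrowed.

- The variational formula and the cubic shift in Section 5 come from [BG].
- Bounding a polynomial by the means of its derivatives follows [AW]; see also [LOTT]. For Lipschitz transport along a renormalization flow, see [Sh].
- The KMS identity goes back to [GV], and [AS] studies it for Hamiltonian PDE. Invariance of each truncated flow is used to compare truncations in [BB].
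- Lemma 6.1 is a version of the counting estimates of [Br, BDNY]. Lemma 6.3 uses the random tensor method of [DNY], in the form of [HP, BLNH, Ka]. The resonant interaction removed there was identified in [BDNY].
- Lemma 3.3 is Young's argument [Y], Lemma 3.5 is in the spirit of determining modes [FP], and restarting on short time intervals is as in [KT].

To our knowledge, Proposition 3.1, the comparison of flows, and the bootstrap through Poisson brackets are new.

### 1.4. Overview

Section 2 collects notation and standard tools. Section 3 states two main estimates and develops the local theory from them. Section 4 proves Theorem 1.2. The main estimates are proved in Sections 5 and 6.

## 2. Preliminaries

### 2.1. Notation

The cutoff $N$ is large and $C$ denotes absolute constants. Multiplicative constants may depend on $T$, but exponents do not. We write $a\lessapprox b$ for $a\le C(\log N)^Cb$.

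We fix $p=(\log N)^2$. A maximum over $N^C$ random variables then costs a constant factor in $L^p$. The same is true of the supremum in $x$ of a trigonometric polynomial of degree $O(N)$. A random variable exceeds $e$ times its $L^p$-norm with probability at most $e^{-p}$.

The projections $P_{\le K}$ are uniformly bounded on $L^4$. For $K\lesssim N$, the operator $\langle\nabla\rangle^sP_K$ has norm $\lessapprox K^s$ on $L^\infty$. We often use
$$\sum_k\langle k\rangle^{-2}\langle n-k\rangle^{-2}\lesssim\langle n\rangle^{-1},\qquad\sum_{|k|\lesssim N}\langle k\rangle^{-2}\langle n-k\rangle^{-1}\lessapprox1.\tag{2.1}$$

### 2.2. Hamiltonian structure

Let $\Gamma_N$ be the space of real pairs $\mathbf u=(\phi,\pi)$ with frequencies $|n|_\infty\le N$, where $\pi$ is the velocity. It carries the norm
$$\|\mathbf u\|^2=\|\phi\|_{H^{1/2}}^2+\|\pi\|_{H^{-1/2}}^2.$$
Let $\Phi_N(t)$ be the flow of (1.1) on $\Gamma_N$ and $H_N$ its Hamiltonian. The flow preserves the probability measure $\nu_N\propto e^{-H_N}d\mathbf u$, whose expectation is denoted by $\mathbb E_N$. In these variables $\mu_{\le N}$ is the product of $\nu_N$ and a Gaussian measure on the higher modes. For $K\le N$, a function $b$ on $\Gamma_K$ is identified with $b\circ P_{\le K}$.

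The free flow $S(t)$ is an isometry of $\Gamma_N$. We set $u^\pm=\frac12(\phi\mp i\langle\nabla\rangle^{-1}\pi)$, on which $S(t)$ acts as $e^{\pm it\langle\nabla\rangle}$.

The symplectic form $\omega(\mathbf u,\mathbf u')=\langle\phi,\pi'\rangle-\langle\pi,\phi'\rangle$ identifies $\Gamma_N$ isometrically with its dual. Hence a linear symplectic map and its inverse have the same norm. Also, the bracket $\{a,b\}=\nabla_\phi a\cdot\nabla_\pi b-\nabla_\pi a\cdot\nabla_\phi b$ satisfies $|\{a,b\}|\le\|Da\|\|Db\|$.

Let $\mathcal L_Nb=\{b,H_N\}$. For $a\in C^1_c$ and $b\in C^1$ we have $\int\{b,ae^{-H_N}\}\,d\mathbf u=0$. This is the *KMS identity*
$$\mathbb E_N[a\,\mathcal L_Nb]=\mathbb E_N\{b,a\}.\tag{2.2}$$

### 2.3. Standard tools

**(T1) Hypercontractivity** [dPG, Section 3.2]. A polynomial $G$ of degree $d$ in a Gaussian process, with values in a normed space, satisfies $\|G\|_{L^q}\lesssim_dq^{d/2}\|G\|_{L^2}$ for $q\ge2$.

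**(T2) Pisier's inequality** [P]. If $B'$ is an independent copy of the Gaussian process $B$, then such a polynomial satisfies $\mathbb E\|G(B)-\mathbb EG\|^2\lesssim\mathbb E\|DG(B)B'\|^2$.

**(T3) Iterated noncommutative Khintchine inequality** [HP, BLNH]. Let $g_a,g'_b$ be independent standard complex Gaussians, and let each index of the tensor $\mathsf T_{abkl}$ take at most $N^C$ values. Then the operator norm of $\sum_{a,b}g_ag_b'\mathsf T_{abkl}$, from $\ell^2_k$ to $\ell^2_l$, is $\lessapprox$ in $L^2$ the largest of the operator norms of $\mathsf T$ for the groupings
$$kab\to l,\qquad k\to abl,\qquad ka\to bl,\qquad kb\to al.$$

**(T4) Boué–Dupuis formula** [BD, Ü]. Let $B$ be a finite-dimensional Brownian motion on a bounded interval, and suppose that $G(B)$ and $e^{-G(B)}$ are square integrable. Then
$$-\log\mathbb Ee^{-G(B)}=\inf_v\mathbb E\Big[G\Big(B+\int_0^\cdot v\Big)+\frac12\int|v|^2\Big],$$
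where the infimum is over progressively measurable $v$.

**(T5) Strichartz estimate.** The position component of $S(t)\mathbf u$ has norm $\lesssim\|\mathbf u\|$ in $L^4([0,1]\times\mathbb T^3)$. This follows from [St] by finite speed of propagation.

**(T6) Christ–Kiselev lemma** [CK]. If an operator $g\mapsto\int K(t,s)g(s)\,ds$ maps $L^{4/3}_{t,x}$ to $L^4_{t,x}$, then so does its restriction to $s<t$, with comparable norm.

## 3. Main estimates and local theory

### 3.1. Main estimates

Set $\kappa=1/11$. The first estimate compares the measures.

**Proposition 3.1 (Lifting).** *For $K\le N$ there is a random smooth map $\Psi:\Gamma_K\to\Gamma_N$ with the following properties.*

1. *$P_{\le K}\Psi$ is the identity, and $\|D\Psi(\mathbf u)\mathbf z-\mathbf z\|\lesssim K^{-\kappa}\|\mathbf z\|$ for all $\mathbf u,\mathbf z\in\Gamma_K$.*
2. *If $\mathbf u$ has law $\nu_K$ and is independent of $\Psi$, then $d_{\rm TV}(\operatorname{Law}\Psi(\mathbf u),\nu_N)\lesssim K^{-\kappa}$.*

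The second estimate concerns a trajectory $\mathbf u(t)=\Phi_N(t)\mathbf u=(u(t),\partial_tu(t))$. Define the quadratic quantity $q$ and its differential $y$ by
$$q(\mathbf u)=u^+u^-,\qquad y(\mathbf u,\mathbf w)=u^+w^-+u^-w^+.$$
For $e(x)=\cos(n\cdot x)$ or $\sin(n\cdot x)$ with $|n|_\infty\le N$, the *basic observables of frequency $|n|_\infty$* are
$$\langle\phi,e\rangle,\qquad\langle\pi,e\rangle,\qquad\langle q(\mathbf u),e\rangle-c_{N,e}.$$
The constants $c_{N,e}$ are fixed in Section 6.2.

For $W,Z\in\Gamma_N$, let $\mathbf w=S(t)W$ and $\mathbf z=S(t)Z$, with position components $w$ and $z$. For dyadic $M\ge4$, define the bilinear forms
$$\mathfrak b(t)(W,Z)=\int V(u(t))\,wz,\qquad\mathfrak r_M(t)(W,Z)=6\big\langle P_{\le M}y(\mathbf u(t),\mathbf w),P_{\le M}y(\mathbf u(t),\mathbf z)\big\rangle.$$
The form $\mathfrak r_M$ is the resonant part of $\mathfrak b$. We write $\|\cdot\|_{>L}$ for the norm of a form restricted to $P_{>L}\Gamma_N$.

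If $\mathbf w=P_{>M^2}\mathbf w$, then only comparable frequencies of $\mathbf u$ and $\mathbf w$ contribute to $P_{\le M}y$. Hence
$$\|P_{\le M}y(\mathbf u,\mathbf w)\|_{L^2}\lessapprox\max_KK^{-1/2}\|P_Ku^+\|_{L^\infty}\,\|\mathbf w\|.\tag{3.1}$$

**Proposition 3.2 (Equilibrium bounds).** *There is a set $\mathrm{Reg}_N$ with $\nu_N(\mathrm{Reg}_N)\ge1-N^{-10}$ on which the following hold for all $t\in[0,1]$, all intervals $I\subset[0,1]$, all $K,M,n$, and all basic observables $f$:*
$$\|P_Ku^\pm(t)\|_{L^\infty}\lessapprox K^{1/2},\qquad|\widehat{F(u(t))}(n)|\lessapprox1,\qquad|f(\mathbf u(t))|\lessapprox1,\tag{3.2}$$
$$\Big\|\int_I\mathfrak b\Big\|\lessapprox|I|^{1/2},\qquad\Big\|\int_I(\mathfrak b-\mathfrak r_M)\Big\|_{>M^2}\lessapprox M^{-1/4}|I|^{1/2}.\tag{3.3}$$
*Moreover, if $f^N$ and $f^K$ are the same basic observable at cutoffs $N\ge K$, and its frequency is at most $K/4$, then*
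$$\|f^N-f^K\|_{L^2(\nu_N)}\lessapprox K^{-1/2}.\tag{3.4}$$

### 3.2. The linearized equation

The linearized equation along $\mathbf u(t)$ is
$$(\partial_t^2+1-\Delta)w+P_{\le N}(V(u)w)=0.\tag{3.5}$$
On $[0,t]$, let $\|w\|_{\mathcal S}=\sup_s\|\mathbf w(s)\|+\|w\|_{L^4_{s,x}}$. Define $\Lambda_N(\mathbf u;t)$ as the least $\Lambda\ge2$ such that

- $\|P_Ku^\pm(s)\|_{L^\infty}\le\Lambda K^{1/2}$ for all $K$ and all $s\in[0,t]$, and
- $\|w\|_{\mathcal S}\le\Lambda\|\mathbf w(0)\|$ for all solutions of (3.5).

This quantity satisfies
$$\Lambda_N(\mathbf u;t+t')\le2\,\Lambda_N(\mathbf u;t)\,\Lambda_N(\mathbf u(t);t').\tag{3.6}$$

In the variable $W(t)=S(-t)\mathbf w(t)$, equation (3.5) reads $\dot W=\mathcal BW$, where $\omega(Z,\mathcal BW)=-\mathfrak b(W,Z)$. We define $\mathcal R$ from $\mathfrak r_M$ in the same way. On an interval $J\subset[0,1]$, let $[W]$ be the $C^{1/2}$-seminorm, and let $\|W\|_{C^{1/2}}=\sup\|W\|+[W]$.

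Approximate $W$ by step functions on $2^j$ equal subintervals of $J$. Consecutive approximations differ by $O(2^{-j/2}[W])$, so by (T5) their difference contributes $O(2^{-j/4}[W])$ to the $L^4$-norm. Therefore
$$\|w\|_{L^4(J\times\mathbb T^3)}\lesssim\|W\|_{C^{1/2}(J)}.\tag{3.7}$$

**Lemma 3.3 (Young's estimate).** *Suppose that $\|\mathcal A(t)\|\le N^2$ and $\|\int_I\mathcal A\|\le a|I|^{1/2}$ for all $I\subset J$, where $a\ge N^{-1}$. Then*
$$\Big[\int^\cdot\mathcal AW\Big]\lessapprox a\big(\sup\|W\|+|J|^{1/2}[W]\big).$$

*Proof.* Bisect $I$ repeatedly and consider the Riemann sums $\sum_{I'}(\int_{I'}\mathcal A)W(\min I')$. The first is at most $a|I|^{1/2}\sup\|W\|$, and consecutive sums differ by at most $a|I|[W]$. After $6\log_2N$ bisections the sum is within $N^{-1}|I|[W]$ of $\int_I\mathcal AW$. ∎

On $\mathrm{Reg}_N$, the lemma applies to $\mathcal B$ and to $P_{>M^2}(\mathcal B-\mathcal R)P_{>M^2}$. The required pointwise bounds follow from (3.1) and (3.2). On a short interval the term containing $[W]$ can be absorbed, and together with (3.7) this gives the following.

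**Corollary 3.4 (Short times).** *There is a constant $C_0$ with the following property. If $\mathbf u\in\mathrm{Reg}_N$, $|J|\le(\log N)^{-C_0}$ and $t_0\in J$, then every solution of (3.5) satisfies $\|W\|_{C^{1/2}(J)}\lessapprox\|W(t_0)\|$. In particular, $\Lambda_N(\mathbf u;(\log N)^{-C_0})\lessapprox1$.*

Iterating this bound loses too much. For longer times we use Poisson brackets.

Let $M\sim(\log N)^{C}$, $L=M^2$ and $\delta=L^{-C'}$, where first $C$ and then $C'$ are taken large. A *cell* is an interval $[j\delta,(j+1)\delta]$. For a pair $\alpha=(f,I)$, consisting of a basic observable of frequency at most $L$ and a cell, set
$$O_\alpha=\frac1\delta\int_If\circ\Phi_N(s)\,ds.$$

**Lemma 3.5 (Determining observables).** *There is an absolute constant $C_1$ such that, for $\mathbf u\in\mathrm{Reg}_N$ and $t\in\delta\mathbb N\cap(0,1]$,*
$$\Lambda_N(\mathbf u;t)\le L^{C_1}\Big(1+\max_{\alpha,\beta}|\{O_\alpha,O_\beta\}(\mathbf u)|\Big).$$
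*The maximum is over pairs whose cells lie in $[0,t]$.*

*Proof. Step 1: An a priori estimate.* Let $J\subset[0,t]$ be a union of consecutive cells and $t_0\in J$. We show that solutions of (3.5) satisfy
$$\|W\|_{C^{1/2}(J)}\le L^C\Big(\|W(t_0)\|+\max_\alpha|DO_\alpha(\mathbf u)\mathbf w(0)|\Big),\tag{3.8}$$
where the maximum is over cells in $J$. Let $A_{\rm hi}=\|P_{>L}W\|_{C^{1/2}(J)}$. Let $A_{\rm obs}$ be the supremum of $|Df(\mathbf u(s))\mathbf w(s)|$ over $s\in J$ and basic observables $f$ of frequency at most $L$. Then $A_{\rm obs}$ controls $P_{\le L}\mathbf w$ and $P_{\le M}y(\mathbf u,\mathbf w)$, up to a factor $L^C$.

Only the position enters $\mathfrak b$. Hence $\mathcal BP_{\le L}W=\mathcal B\widetilde W$, where the path $\widetilde W(s)=S(-s)(P_{\le L}w(s),0)$ has Lipschitz norm at most $L^CA_{\rm obs}$. Lemma 3.3 gives
$$\|W\|_{C^{1/2}}\lessapprox\|W(t_0)\|+A_{\rm hi}+L^CA_{\rm obs}.$$
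The high frequencies solve
$$P_{>L}\dot W=P_{>L}(\mathcal B-\mathcal R)P_{>L}W+P_{>L}\mathcal RP_{>L}W+P_{>L}\mathcal B\widetilde W.$$
By (3.1), the middle term has norm $\lessapprox\|P_{\le M}y(\mathbf u,\mathbf w-P_{\le L}\mathbf w)\|_{L^2}\le L^CA_{\rm obs}$. Applying Lemma 3.3 to the other two terms, we obtain
$$A_{\rm hi}\lessapprox\|W(t_0)\|+M^{-1/4}A_{\rm hi}+L^CA_{\rm obs}.$$
The term $M^{-1/4}A_{\rm hi}$ is absorbed by the choice of $M$.

Next, $s\mapsto Df(\mathbf u(s))\mathbf w(s)$ has $C^{1/2}$-seminorm at most $L^C\|W\|_{C^{1/2}}$. This is clear for linear $f$. For quadratic $f$, set $\tilde u^\pm(s)=e^{\mp is\langle\nabla\rangle}u^\pm(s)$. Then
$$\widehat{y(\mathbf u,\mathbf w)}(n)=\sum_\pm\sum_ke^{\pm is(\langle k\rangle-\langle n-k\rangle)}\,\widehat{\tilde u^\pm}(s,k)\,\widehat{W^\mp}(s,n-k).$$
Here $|\langle k\rangle-\langle n-k\rangle|\le|n|$. By (3.2), both $\tilde u^\pm$ and $\partial_s\tilde u^\pm$ have $H^{-1/2}$-norm $\lessapprox1$. The claim follows from Cauchy–Schwarz.

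Comparing each value with its cell average gives
$$A_{\rm obs}\le\max_\alpha|DO_\alpha(\mathbf u)\mathbf w(0)|+L^C\delta^{1/2}\|W\|_{C^{1/2}}.$$
The choice of $\delta$ now yields (3.8).

*Step 2: Duality.* Let $\mathbf z$ be the solution of (3.5) whose initial value is the Hamiltonian vector field of $O_\alpha$ at $\mathbf u$. Then $\|\mathbf z(0)\|=\|DO_\alpha(\mathbf u)\|$ and $DO_\beta(\mathbf u)\mathbf z(0)=\pm\{O_\alpha,O_\beta\}(\mathbf u)$.

Let $s_\alpha$ be the left endpoint of the cell of $\alpha$. The flow is symplectic, so $\mathbf z(s_\alpha)$ is the Hamiltonian vector field of $O_\alpha\circ\Phi_N(-s_\alpha)$ at $\mathbf u(s_\alpha)$. By Corollary 3.4 on that cell, $\|\mathbf z(s_\alpha)\|\le L^C$. Estimate (3.8) on $[0,s_\alpha]$, with $t_0=s_\alpha$, therefore gives
$$\|DO_\alpha(\mathbf u)\|\le L^C\big(1+\max_\beta|\{O_\alpha,O_\beta\}(\mathbf u)|\big).$$
Insert this into (3.8) on $[0,t]$, with $t_0=0$, and use (3.7) and (3.2). ∎

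### 3.3. Stability and comparison of flows

In this subsection $t\le T$, the parameter $\Lambda\ge\log N$ is large in terms of $T$, and $r=\Lambda^{-10}$.

**Lemma 3.6 (Stability).** *If $\Lambda_N(\mathbf u;t)\le\Lambda$, $\|\mathbf u'-\mathbf u\|\le3r$ and $s\in[0,t]$, then*
$$\|\Phi_N(s)\mathbf u'-\Phi_N(s)\mathbf u\|\le1,\qquad\|D\Phi_N(s)(\mathbf u')\|+\|D^2\Phi_N(s)(\mathbf u')\|\le\Lambda^C.$$

*Proof.* Let $\|\cdot\|_*$ be the norm of $L^1_tH^{-1/2}_x+L^{4/3}_{t,x}$. A solution of (3.5) with right-hand side $P_{\le N}g$ satisfies
$$\|w\|_{\mathcal S}\lesssim\Lambda\|\mathbf w(0)\|+\Lambda^2\|g\|_*.$$
Indeed, let $\mathcal U(s)=D\Phi_N(s)(\mathbf u)$, so that $\omega(\mathbf z,\mathcal U(s)^{-1}(0,P_{\le N}g))=\omega(\mathcal U(s)\mathbf z,(0,P_{\le N}g))$. By duality, $\int_0^s\mathcal U^{-1}(0,P_{\le N}g)$ has norm $\lesssim\Lambda\|g\|_*$. This controls $\sup\|\mathbf w\|$. The $L^4$-bound follows from Minkowski's inequality for the $L^1_tH^{-1/2}_x$ part and from (T6) for the $L^{4/3}$ part.

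The difference $w=u'-u$ solves this equation with $g=-3uw^2-w^3$. By Hölder's inequality, $\|w_1w_2w_3\|_*\le\prod\|w_j\|_{\mathcal S}$.

Consider $P_Ku\cdot w_1w_2$. The term $P_Ku\cdot P_{\le K/8}w_1P_{\le K/8}w_2$ has frequency $\sim K$, so its $L^2_tH^{-1/2}_x$-norm is $\lesssim\Lambda\|w_1\|_{L^4}\|w_2\|_{L^4}$. In the remaining terms one factor is $P_{>K/8}w_j$, whose $L^2_{t,x}$-norm is $\lesssim K^{-1/2}\|w_j\|_{\mathcal S}$. These terms are bounded in $L^{4/3}_{t,x}$. Summing over $K$ gives
$$\|uw_1w_2\|_*\lesssim\Lambda^2\|w_1\|_{\mathcal S}\|w_2\|_{\mathcal S}.$$
Thus $w$ is the fixed point of a contraction on a ball of radius $\Lambda^{-5}$ in $\mathcal S$. Differentiating the fixed point equation twice in the data gives the remaining bounds. ∎

Let $\mathrm{cl}_\Lambda$ be a smooth function that is the identity on $[-\Lambda/2,\Lambda/2]$, is bounded by $\Lambda$, and has first two derivatives $O(1)$. A *$\Lambda$-observable* is a function $\mathrm{cl}_\Lambda\circ f$, where $f$ is a basic observable of frequency at most $\Lambda$. On the balls in Lemma 3.6 we have $\|u'^+(s)\|_{H^{-1/2}}\lesssim\Lambda^2$. Hence the composition of a $\Lambda$-observable with the flow has $C^2$-norm at most $\Lambda^C$ there.

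Now let $K\le N$ and $\eta=K^{-\kappa}$. For $a\in C^1_c(\Gamma_N)$, let $\bar a=\mathbb E[a\circ\Psi]$, which is a function on $\Gamma_K$. Proposition 3.1 and the chain rule give $\|D\bar a\|_\infty\lesssim\|Da\|_\infty$. For functions $b$ on $\Gamma_K$ they also give
$$\begin{aligned}|\mathbb E_N[ab]-\mathbb E_K[\bar ab]|&\lesssim\eta\,\|a\|_\infty\sup|b|,\\ |\mathbb E_N\{b,a\}-\mathbb E_K\{b,\bar a\}|&\lesssim\eta\,\|Da\|_\infty\sup\|Db\|,\end{aligned}\tag{3.9}$$
with suprema over $P_{\le K}\operatorname{supp}a$. For the second line, note that $\{b,\cdot\}$ differentiates along a vector in $\Gamma_K$, and $D\Psi$ changes this vector by a relative amount $O(\eta)$.

Define
$$\mathcal G_t=\{\mathbf u\in\Gamma_N:\ \Lambda_N(\mathbf u;t)\le\Lambda,\ \Lambda_K(P_{\le K}\mathbf u;t)\le\Lambda\}.$$
This set is bounded. A superscript $r$ denotes the $r$-neighborhood of a set.

**Proposition 3.7 (Comparison of flows).** *For every $\Lambda$-observable $f$ on $\Gamma_K$ and every $s\in[0,t]$,*
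$$\|f\circ\Phi_N(s)-f\circ\Phi_K(s)\|_{L^2(\mathcal G_t^r,\nu_N)}\lesssim\Lambda^C\eta^{1/4}.$$

*Proof. Step 1: Correlations are almost conserved.* Let $a$ be supported in $\mathcal G_t^{2r}$ and $b$ in $(P_{\le K}\mathcal G_t)^{3r}$, both with $C^1$-norm at most $\Lambda^C$. Set $a_s=a\circ\Phi_N(-s)$ and $b_s=b\circ\Phi_K(-s)$. By Lemma 3.6 and symplecticity, these have $C^1$-norm at most $\Lambda^C$ for $s\in[0,t]$. We claim that
$$\mathbb E_N[a_sb_s]=\mathbb E_N[ab]+O(\Lambda^C\eta^{1/2}).\tag{3.10}$$

Let $\Theta(s,\sigma)=\mathbb E_N[a_sb_\sigma]$ and $\widetilde\Theta(s,\sigma)=\mathbb E_K[\overline{a_s}\,b_\sigma]$. The KMS identities at the two cutoffs give
$$\partial_s\Theta=\mathbb E_N\{b_\sigma,a_s\},\qquad\partial_\sigma\widetilde\Theta=-\mathbb E_K\{b_\sigma,\overline{a_s}\}.$$
Both derivatives are $O(\Lambda^C)$. By (3.9), both $\Theta-\widetilde\Theta$ and $\partial_s\Theta+\partial_\sigma\widetilde\Theta$ are $O(\Lambda^C\eta)$.

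Put $h=\eta^{1/2}$. It follows that $\Theta$ varies by $O(\Lambda^Ch)$ over distances $h$. For $s\le t-h$,
$$\frac d{ds}\,\frac1h\int_0^h\Theta(s,s+\sigma)\,d\sigma=\frac1h\int_0^h(\partial_s\Theta+\partial_\sigma\widetilde\Theta)(s,s+\sigma)\,d\sigma+O(\Lambda^C\eta/h)=O(\Lambda^Ch).$$
Integrating in $s$ proves (3.10).

*Step 2: Choice of test functions.* Choose smooth cutoffs $\chi$ on $\Gamma_N$ and $\chi'$ on $\Gamma_K$, with values in $[0,1]$ and derivatives $O(1/r)$. We require that

- $\chi=1$ on $\mathcal G_t^r$ and $\operatorname{supp}\chi\subset\mathcal G_t^{2r}$;
- $\chi'=1$ on $(P_{\le K}\mathcal G_t)^{2r}$ and $\operatorname{supp}\chi'\subset(P_{\le K}\mathcal G_t)^{3r}$.

Mollified functions of the distance have these properties.

Let $d=f\circ\Phi_N(s)-f\circ\Phi_K(s)$, $a=\chi d$ and $b=\chi'\cdot f\circ\Phi_K(s)$. Then $b_s=\chi'_sf$. By the invariance of $\nu_N$ and (3.10),
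$$\mathbb E_N[\chi d^2]=\mathbb E_N[a_sf]-\mathbb E_N[ab]=\mathbb E_N[a_sf(1-\chi_s')]+O(\Lambda^C\eta^{1/2}).$$
Since $|a_sf|\le2\Lambda^2\chi_s$, it remains to bound $\mathbb E_N[\chi_s(1-\chi_s')]$. By invariance and (3.10), this equals $\mathbb E_N[\chi(1-\chi')]+O(\Lambda^C\eta^{1/2})$. Finally, $\chi(1-\chi')=0$. ∎

### 3.4. The local bound

**Proposition 3.8.** *There is a constant $C_2$ such that, with $\tau=(\log\log N)^{-C_2}$,*
$$\nu_N\big(\Lambda_N(\mathbf u;\tau)>(\log N)^{C_2}\big)\le(\log N)^{-5}.$$

*Proof.* Take $L,\delta,C_1$ from Lemma 3.5. Set $\Lambda=L^{C_1+7}$ and $K\sim\Lambda^{C_3}$, where $C_3$ is large. Consider times $t\in\delta\mathbb N$ with $t\le(\log K)^{-C_0}$.

Define $O_\alpha^N$ and $O_\alpha^K$ as in Section 3.2, at cutoffs $N$ and $K$, but with $f$ replaced by $\mathrm{cl}_\Lambda\circ f$. By (3.2), $O^N_\alpha=O_\alpha$ near each point of $\mathrm{Reg}_N$. Since these functions are time averages,
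$$|\mathcal L_NO^N_\alpha|+|\mathcal L_KO^K_\alpha|\le4\Lambda/\delta.$$
Let $Q_\alpha=O^N_\alpha-O^K_\alpha$. For cells in $[0,t]$, Proposition 3.7, (3.4) and invariance give
$$\|Q_\alpha\|_{L^2(\mathcal G_t^r)}\lesssim\Lambda^C\eta^{1/4}.$$
We decompose
$$\{O^N_\alpha,O^N_\beta\}-\{O^K_\alpha,O^K_\beta\}=-\{O^N_\beta,Q_\alpha\}+\{O^K_\alpha,Q_\beta\}.\tag{3.11}$$

Let $\{c,Q\}$ be either bracket on the right. Let $\chi$ be a cutoff as above that equals $1$ on $\mathcal G_t$ and is supported in $\mathcal G_t^r$. By Lemma 3.6, the function $g=\chi\{c,Q\}$ has $C^1$-norm at most $\Lambda^C$. Leibniz's rule gives
$$\mathbb E_N[\chi\{c,Q\}^2]=\mathbb E_N\{c,gQ\}-\mathbb E_N[Q\{c,g\}].$$
If $c=O^N_\beta$, the first term on the right equals $\mathbb E_N[gQ\,\mathcal L_Nc]$ by (2.2). If $c=O^K_\alpha$, it equals $\mathbb E_N[gQ\,\mathcal L_Kc]+O(\Lambda^C\eta)$, by (3.9) and (2.2) at cutoff $K$. Every remaining term contains an undifferentiated factor $Q$. Therefore
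$$\mathbb E_N[\chi\{c,Q\}^2]\lesssim\Lambda^C\eta^{1/4}.$$

There are at most $\Lambda^C$ triples $(t,\alpha,\beta)$, and the exponents $C$ do not depend on $C_3$. We use Chebyshev's inequality and Propositions 3.1 and 3.2. If $C_3$ is large, then outside a set of measure $(\log N)^{-5}$:

- $\mathbf u\in\mathrm{Reg}_N$ and $P_{\le K}\mathbf u\in\mathrm{Reg}_K$;
- for each $t$ with $\mathbf u\in\mathcal G_t$, the difference (3.11) is at most $1$ in absolute value for all cells in $[0,t]$.

Fix such a point $\mathbf u$. Corollary 3.4 at cutoff $K$ gives $\Lambda_K(P_{\le K}\mathbf u;t)\le(\log K)^C\le L^{1/4}$. Consequently $\|DO^K_\alpha\|\le L^2$.

Suppose that $\Lambda_N(\mathbf u;t)\le\Lambda$. Then $\mathbf u\in\mathcal G_t$, so $|\{O_\alpha,O_\beta\}|\le L^4+1$. Lemma 3.5 improves the bound to $\Lambda_N(\mathbf u;t)\le L^{C_1+5}$. Corollary 3.4 on the next cell then gives $\Lambda_N(\mathbf u;t+\delta)\le\Lambda$.

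The induction starts at $t=\delta$, by Corollary 3.4. It continues up to $(\log K)^{-C_0}$, and $\log K\sim\log\log N$. ∎

## 4. Global well-posedness and invariance

### 4.1. Global bounds

Fix $T\ge1$. Apply Proposition 3.8 at the times $j\tau\le T$, and use the invariance of $\nu_N$ and (3.6). Outside a set of measure $(\log N)^{-2}$, we obtain
$$\Lambda_N(\mathbf u;T)\le\exp\big(CT(\log\log N)^{C_2+1}\big)=N^{o(1)}.\tag{4.1}$$
Similarly, (3.2) holds on all of $[0,T]$ outside a set of measure $O(N^{-10})$.

### 4.2. Proof of Theorem 1.2

*The measure.* By Proposition 3.1, the marginal of $\nu_N$ on $\Gamma_K$ is within $O(K^{-\kappa})$ of $\nu_K$ in total variation. Hence each finite-dimensional marginal of $\mu_{\le N}$ is a Cauchy sequence in total variation. The limits define a measure $\mu$ with
$$d_{\rm TV}\big((P_{\le N})_\#\mu,\nu_N\big)\lesssim N^{-\kappa}.\tag{4.2}$$

By (3.2) at cutoff $K$, we have $\|P_Ku^+\|_{L^2}\le K^{1/2}(\log K)^C$ outside an event of probability $O(K^{-\kappa})$. This holds under $\mu$ and under every $\mu_{\le N}$; for $K>N$ it is a Gaussian estimate. So the high frequencies are uniformly small in probability in $\mathscr H^{-1/2-\epsilon}$. It follows that $\mu$ lives on this space and is the weak limit of $\mu_{\le N}$.

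*Convergence.* Let $\Lambda=N^\theta$ with $\theta>0$ small, and let $\mathcal G_T$ be the set of Section 3.3 for the cutoffs $N$ and $2N$. By Section 4.1 and (4.2), outside a set of $\mu$-measure $O((\log N)^{-2})$, the datum $P_{\le2N}\mathbf u$ lies in $\mathcal G_T$ and both trajectories satisfy (3.2) on $[0,T]$.

Apply Proposition 3.7 to the linear $\Lambda$-observables, at a grid of times with mesh $\Lambda^{-6}$. If $\theta$ is small, Chebyshev's inequality shows that their values on the two trajectories differ by at most $\Lambda^{-3}$, outside a further set of measure $O(N^{-\kappa/4})$. By (3.2), the clipping is inactive and the time derivatives of these values are $\lessapprox\Lambda^2$. So they differ by $O(\Lambda^{-3})$ at all times in $[0,T]$.

The frequencies above $\Lambda$ contribute $\lessapprox\Lambda^{-\epsilon}$ to the $\mathscr H^{-1/2-\epsilon}$-norm, again by (3.2). Therefore
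$$\sup_{0\le t\le T}\big\|P_{\le2N}u_{\le2N}[t]-P_{\le N}u_{\le N}[t]\big\|_{\mathscr H^{-1/2-\epsilon}}\lessapprox N^{-\theta\min(1,\epsilon)}$$
outside a set of $\mu$-measure $O((\log N)^{-2})$.

Both this bound and the exceptional probabilities are summable over dyadic $N$. By the Borel–Cantelli lemma, $P_{\le N}u_{\le N}$ converges almost surely. The remainder $P_{>N}u_{\le N}$ is a free wave and tends to zero. Negative times follow from the symmetry $\pi\mapsto-\pi$, and we let $T$ range over the integers.

*Invariance.* By (4.2) and the invariance of $\nu_N$, the law of $\Phi_N(t)P_{\le N}\mathbf u$ under $\mu$ is within $O(N^{-\kappa})$ of $(P_{\le N})_\#\mu$. Letting $N\to\infty$ gives $\operatorname{Law}_\mu(u[t])=\mu$. ∎

## 5. The Gibbs measure

### 5.1. A polynomial model

For dyadic $K$, let $X_K(t)$, $t\in[0,1]$, be independent real Brownian motions with covariance $t\,\mathcal CP_K$. We run them one after another in increasing order of $K\le N$. One further block produces a white noise $\pi=P_{\le N}\pi$. The whole process is denoted by $B$. Set
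$$X_{K,t}=\sum_{J<K}X_J(1)+X_K(t),\qquad X=X_{N,1},\qquad Y_K=\int_0^1\mathcal CP_K:\!X_{K,t}^3\!:dt,$$
$$Y=\sum_{K\le N}Y_K,\qquad\zeta=X-Y,\qquad\boldsymbol\zeta=(\zeta,\pi).$$
Each Gaussian field is Wick-ordered with its own variance.

The model $\boldsymbol\zeta$ is an odd cubic polynomial in $B$, and its law is translation invariant. The model at cutoff $2N$ projects onto the model at cutoff $N$. Let $\mathfrak H=H^1\times L^2$ be the Cameron–Martin space of $(X,\pi)$.

Since $\sum_{|n|>M}\langle n\rangle^{-4}\lesssim M^{-1}$, Hölder's inequality for Schatten norms gives, for any operator $A$,
$$\|A\|_{{\rm HS}(H^1,H^{-1})}\lesssim\|A\|_{L^2\to L^2},\qquad\|AP_{>M}\|_{{\rm HS}(H^1,H^{-1})}\lesssim M^{-1/4}\|A\|_{L^2\to L^2}.\tag{5.1}$$

**Lemma 5.1.** *In $L^p$ of the probability space,*
$$\|P_K\zeta\|_{L^\infty}\lessapprox K^{1/2},\quad\|P_KV(\zeta)\|_{L^\infty}\lessapprox K,\quad\|F(\zeta)-P_{\le N}:\!X^3\!:\|_{H^{-1}}\lessapprox1,\quad\|D\boldsymbol\zeta\|\lessapprox1.$$
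*Here $D\boldsymbol\zeta$ is regarded as an operator from the Cameron–Martin space of $B$ to $\mathfrak H$. Moreover,*
$$\sum_{|k|_\infty\le N}\big|\mathbb E|\widehat\zeta(k)|^2-\langle k\rangle^{-2}\big|\lessapprox1.\tag{5.2}$$

*Proof.* By (T1) and (2.1), $\|X_{K,t}\|_{L^\infty}\lessapprox K^{1/2}$ and $\|P_K:\!X^2\!:\|_{L^\infty}\lessapprox K$. Hence $\|Y_K\|_{L^\infty}\lessapprox K^{-1/2}$, which gives the first bound and (5.2). Multiplying dyadic pieces gives $\|P_K(Y^2)\|_{L^\infty}\lessapprox K^{-1/2}$ and
$$\|P_K(XY)\|_{L^\infty}+\|P_K(XY^2)\|_{L^\infty}\lessapprox K^{1/2}.$$
The second bound follows.

The derivative of $Y_K$ is an average of the operators $3\,\mathcal CP_K:\!X_{K,t}^2\!:$, applied to the variation of $X_{K,t}$. These operators have norm $\lessapprox K^{-1}$ on $L^2$ and norm $\lessapprox1$ from $L^2$ to $H^1$. This gives the fourth bound.

For the third bound, write
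$$F(\zeta)-P_{\le N}:\!X^3\!:\;=P_{\le N}\big(-3:\!X^2\!:Y+3XY^2-Y^3+\gamma_N\zeta\big).$$
Only $:\!X^2\!:Y_K$ remains to be estimated. With $X'=X-X_{K,1}$,
$$:\!X^2\!:Y_K=\;:\!X_{K,1}^2\!:Y_K+2X'\,X_{K,1}Y_K\,+:\!X'^2\!:Y_K.$$

The fields $X'$ and $:\!X'^2\!:$ are stationary and independent of $(X_{K,1},Y_K)$. Their Fourier coefficients have second moments $\lesssim\langle n\rangle^{-1}$. By (2.1), multiplying a fixed function $f$ by either field gives a mean-square $H^{-1}$-norm $\lessapprox\|f\|_{L^2}$. This handles the last two terms.

The first term is odd in $B$, so it has mean zero. Its derivative is an average of operators of norm $\lessapprox1$ on $L^2$, applied to variations of $X_{K,t}$. Now (T2) and (5.1) bound it in $H^{-1}$, and (T1) gives the higher moments. ∎

### 5.2. Transfer to the Gibbs measure

Let $\mathbf h_1,\mathbf h_2,\dots$ be independent copies of $(X,\pi)$. For a $j$-linear map $R$ on $\Gamma_N$ with values in a normed space, set
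$$[R]^2=\mathbb E\|R(\mathbf h_1,\dots,\mathbf h_j)\|^2.$$
For scalar $R$, this is the Hilbert–Schmidt norm on $\mathfrak H$. For a polynomial $g$ on $\Gamma_N$ of bounded degree $d$, with values in a finite-dimensional normed space, set
$$⟦g⟧=\sum_{j\ge0}\big(\mathbb E[D^jg(\boldsymbol\zeta)]^2\big)^{1/2},\qquad\mathcal N(g)^2=\sum_{j\ge0}\big[\mathbb ED^jg(\boldsymbol\zeta)\big]^2.$$
The values of $Dg$ are normed by $[\,\cdot\,]$.

**Lemma 5.2 (Transfer).** *We have*
$$\|g\|_{L^p(\nu_N)}\lessapprox⟦g⟧,\qquad⟦g⟧\lessapprox\|\mathbb Eg(\boldsymbol\zeta)\|+⟦Dg⟧.$$
*By iteration, $\|g\|_{L^p(\nu_N)}\lessapprox⟦g⟧\lessapprox\mathcal N(g)$.*

*Proof. The second inequality.* Apply (T2) to $g(\boldsymbol\zeta)$. Given $B$, the vector $D\boldsymbol\zeta(B)B'$ is Gaussian, with covariance at most $\|D\boldsymbol\zeta\|^2$ times that of $\mathbf h_1$. By Jensen's inequality,
$$\mathbb E\|g(\boldsymbol\zeta)-\mathbb Eg(\boldsymbol\zeta)\|^2\lesssim\mathbb E\big(\|D\boldsymbol\zeta\|^2[Dg(\boldsymbol\zeta)]^2\big).$$
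Cauchy–Schwarz, Lemma 5.1 and (T1) show that the right side is $\lessapprox\mathbb E[Dg(\boldsymbol\zeta)]^2$.

*The first inequality.* We use (T4) with the drift $l-v^0$, where $v^0=\mathcal C^{1/2}P_K:\!X_{K,t}^3\!:$ in block $K$ and $v^0=0$ in the last block. The shifted field is $\boldsymbol\zeta+\mathbf Z$, and $\|\mathbf Z\|_{\mathfrak H}\le\|l\|$, where $\|l\|$ is the space-time $L^2$-norm. Let $Z$ be the position component of $\mathbf Z$, and set
$$\mathcal F(l)=\mathbb E\big[U_N(\zeta+Z)+\tfrac12\|l-v^0\|^2\big].$$
Wick powers are martingales, so $\mathbb E\langle v^0,l\rangle=\mathbb E\langle:\!X^3\!:,Z\rangle$. Therefore
$$\mathcal F(l)-\mathcal F(0)=\mathbb E\Big[\langle F(\zeta)-:\!X^3\!:,Z\rangle+\int\Big(\tfrac12V(\zeta)Z^2+\zeta Z^3+\tfrac14Z^4\Big)+\tfrac12\|l\|^2\Big].\tag{5.3}$$

In $\int P_KV(\zeta)\,Z^2$ and in $\int P_K\zeta\,Z^3$, at least one factor $Z$ has frequency $\gtrsim K$. Hence these integrals are bounded, respectively, by constant multiples of
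$$K^{-1}\|P_KV(\zeta)\|_{L^\infty}\|Z\|_{H^1}\|Z\|_{L^4}\qquad\text{and}\qquad K^{-1/2}\|P_K\zeta\|_{L^\infty}\|Z\|_{H^1}^{1/2}\|Z\|_{L^4}^{5/2}.$$
Young's inequality and Lemma 5.1 now give
$$\mathcal F(l)-\mathcal F(0)\ge\tfrac14\mathbb E\|l\|^2-(\log N)^C.$$

Normalize $⟦g⟧=1$ and let $\Xi=\sum_j[D^jg(\boldsymbol\zeta)]$. Any $j$-linear map satisfies
$$R(\mathbf Z,\dots,\mathbf Z)=\mathbb E_{\mathbf h}\Big[R(\mathbf h_1,\dots,\mathbf h_j)\prod_i\langle\mathbf h_i,\mathbf Z\rangle_{\mathfrak H}\Big],$$
and this has norm at most $[R]\,\|\mathbf Z\|_{\mathfrak H}^j$. Taylor's formula thus gives $\|g(\boldsymbol\zeta+\mathbf Z)\|^{1/d}\le\Xi^{1/d}(1+\|l\|)$. Applying (T4) to $U_N$ and to $U_N-\|g\|^{1/d}$, we obtain
$$\log\mathbb E_Ne^{\|g\|^{1/d}}\le\sup_l\Big(\mathbb E\big[\Xi^{1/d}(1+\|l\|)\big]-\mathcal F(l)+\mathcal F(0)\Big)\lessapprox1.$$
This implies the bound in $L^p$. ∎

We record two consequences.

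First, suppose that scalar polynomials $g_n$ satisfy $g_n(\mathbf u(\cdot+x))=e^{in\cdot x}g_n(\mathbf u)$. For each $j$, the forms $\mathbb ED^jg_n(\boldsymbol\zeta)$ are then mutually orthogonal. Hence
$$\Big\|\sup_x\Big|\sum_{|n|\lesssim N}g_ne^{in\cdot x}\Big|\Big\|_{L^p(\nu_N)}\lessapprox\Big(\sum_n\mathcal N(g_n)^2\Big)^{1/2}.\tag{5.4}$$

Second, let $m(\phi)=1+N^{-1/2}\|\phi\|_{L^\infty}$. For a polynomial $g$ in $\phi$ alone,
$$\|g(\phi)\|\le a\,m(\phi)^C\ \text{ for all }\phi\quad\Longrightarrow\quad⟦g⟧\lessapprox a.\tag{5.5}$$
Indeed, $D^jg(\zeta)(h_1,\dots,h_j)$ is a fixed linear combination of values of $g$ at points $\zeta+\sum_i\lambda_ih_i$, with fixed $\lambda_i$. At these points $m\lessapprox1$ in $L^p$.

### 5.3. Proof of Proposition 3.1

It suffices to construct a lift from $\Gamma_N$ to $\Gamma_{2N}$ with both errors $\lessapprox N^{-1/10}$. The general case follows by composing independent lifts, since the errors are summable. The new velocity modes are independent white noise, so we consider only the position.

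For $\phi=P_{\le N}\phi$, let
$$u_t=\phi+X_{2N}(t),\qquad\mathcal Q=\mathcal CP_{2N},\qquad Y'=\int_0^1\mathcal Q:\!u_t^3\!:dt,\qquad\zeta'=u_1-Y'.$$
Wick powers of $u_t$ use the variance $\sigma_N+t(\sigma_{2N}-\sigma_N)$. Below, $F$ and $V$ refer to the cutoff $2N$. The marginal of $\nu_{2N}$ on $\Gamma_N$ is proportional to $e^{-\mathcal W}\nu_N$, where
$$\mathcal W(\phi)=-\log\mathbb E\exp\big(U_N(\phi)-U_{2N}(u_1)\big).$$

We use the following bounds, which hold in every fixed moment, up to factors $\lessapprox m(\phi)^C$:
$$\|u_t\|_{L^\infty}\lesssim N^{1/2},\qquad\|Y'\|_{L^\infty}\lesssim N^{-1/2},\qquad\|D_\phi Y'\|_{L^2\to L^2}\lesssim N^{-1}.\tag{5.6}$$

*Step 1: The conditional law.* Apply (T4) to the single block $2N$, with the drift $l-\mathcal C^{1/2}P_{2N}:\!u_t^3\!:$. Let $\mathcal W_0(\phi)$ be the value at $l=0$ of the variational functional for $\mathcal W(\phi)$. Formula (5.3) holds with $(\zeta,X)$ replaced by $(\zeta',u_1)$.

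Now $\|Z\|_{L^2}\le N^{-1}\|l\|$, and $V\ge-CN$ pointwise. So the integral in (5.3), which is a second-order Taylor remainder of $U_{2N}$, is at least $-CN^{-1}\|l\|^2$. By (5.6), $\|F(\zeta')-P_{\le2N}:\!u_1^3\!:\|_{L^2}\lessapprox N^{1/2}m^C$. Minimizing over $l$ gives
$$0\le\mathcal W_0(\phi)-\mathcal W(\phi)\lessapprox N^{-1}m(\phi)^C.\tag{5.7}$$

Let $\rho_\phi$ be the conditional law of the position under $\nu_{2N}$, given that its low-frequency part is $\phi$. For bounded $g$, using the drift with $l=0$ in (T4) gives
$$-\log\int e^{-g}d\rho_\phi\le\mathbb Eg(\zeta')+\mathcal W_0-\mathcal W.$$
By the variational characterization of entropy, the relative entropy of $\operatorname{Law}(\zeta')$ with respect to $\rho_\phi$ is at most $\mathcal W_0-\mathcal W$. Pinsker's inequality yields
$$d_{\rm TV}(\operatorname{Law}(\zeta'),\rho_\phi)\lessapprox N^{-1/2}m(\phi)^C.\tag{5.8}$$

*Step 2: The marginal.* We show that $⟦\mathcal W_0-c⟧\lessapprox N^{-1/10}$ for some constant $c$. The martingale property gives $\mathcal W_0=\mathrm{const}+\mathcal W_2+\mathcal W_3$, where
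$$\begin{aligned}\mathcal W_2&=\frac{\gamma_{2N}-\gamma_N}2\int\phi^2-\frac12\,\mathbb E\int_0^1\langle:\!u_t^3\!:,\mathcal Q:\!u_t^3\!:\rangle\,dt,\\ \mathcal W_3&=\mathbb E\int\Big(-\gamma_{2N}u_1Y'+\tfrac12V(u_1)Y'^2-u_1Y'^3+\tfrac14Y'^4\Big).\end{aligned}$$
By (5.6), $|D\mathcal W_3(\phi)z|\lessapprox N^{-1/2}m^C\|z\|_{L^2}$. So (5.5) and Lemma 5.2 give $⟦\mathcal W_3-\mathbb E\mathcal W_3(\zeta)⟧\lessapprox N^{-1/2}$.

Since $D\mathcal W_2$ is odd, two applications of Lemma 5.2 reduce the bound for $\mathcal W_2$ to a bound for $⟦D^2\mathcal W_2⟧$. The Hessian is
$$D^2\mathcal W_2(z,z')=(\gamma_{2N}-\gamma_N)\langle z,z'\rangle-\mathbb E\int_0^1\Big(9\langle:\!u_t^2\!:z,\mathcal Q:\!u_t^2\!:z'\rangle+6\langle u_tzz',\mathcal Q:\!u_t^3\!:\rangle\Big)dt.$$
Its norm on $L^2\times L^2$ is $\lessapprox m^C$. Let $M\sim N^{2/5}$. By (5.1) and (5.5), the part in which $z$ or $z'$ has frequency above $M$ contributes $\lessapprox M^{-1/4}$.

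Consider an entry $A_{nk}=D^2\mathcal W_2(e^{in\cdot x},e^{-ik\cdot x})$ with $|n|_\infty,|k|_\infty\le M$. By (5.6), its $L^2$-gradient is $\lessapprox N^{-1/2}m^C$. Since $\|\zeta-X\|_{L^2}\lessapprox1$, Lemma 5.2 and (5.5) give
$$⟦A_{nk}⟧\lessapprox N^{-1/2}+|\mathbb EA_{nk}(X)|.$$
This Gaussian mean vanishes for $n\ne k$.

For $n=k$, let $c_t(j)$ be the variance of the $j$-th Fourier mode of $X_{2N,t}$, and let $\dot c=\partial_tc_t$ be the symbol of $\mathcal Q$. Wick powers of different orders are orthogonal, so
$$\mathbb EA_{nn}(X)=\gamma_{2N}-\gamma_N-18\int_0^1\sum_j(c_t*c_t)(j)\,\dot c(j+n)\,dt.$$
At $n=0$, the last term equals $6\int_0^1\partial_t(c_t*c_t*c_t)(0)\,dt=\gamma_{2N}-\gamma_N$. Thus $\mathbb EA_{00}(X)=0$. For other $n$, only frequencies $|j|\sim N$ contribute. There $c_t*c_t\lesssim N^{-1}$, and $\|\dot c(\cdot+n)-\dot c\|_{\ell^1}\lesssim|n|$. Hence $|\mathbb EA_{nn}(X)|\lesssim M/N$.

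Summing the squares of the entries with the weights $\langle n\rangle^{-2}\langle k\rangle^{-2}$, we conclude that
$$⟦D^2\mathcal W_2⟧\lessapprox M^{-1/4}+M(N^{-1/2}+M/N)\lesssim N^{-1/10}.$$

The models at cutoffs $N$ and $2N$ are consistent. So Lemma 5.2 applies to $\mathcal W_0-c$ under both $\nu_N$ and $\nu_{2N}$, with the same constant $c$. Together with (5.7), this gives a set $\mathcal A\subset\Gamma_N$ on which $m\lessapprox1$ and $|\mathcal W-c|\lessapprox N^{-1/10}$. This set has probability at least $1-N^{-1}$ under both $\nu_N$ and the marginal of $\nu_{2N}$.

On $\mathcal A$, the density of the marginal with respect to $\nu_N$ is constant up to a relative error $\lessapprox N^{-1/10}$. Both measures give $\mathcal A$ almost full mass, so their distance in total variation is $\lessapprox N^{-1/10}$.

*Step 3: The map.* Let $\varrho=N^{1/2}(\log N)^C$ with $C$ large. Define the lift by the formula for $\zeta'$, but evaluate the cubic polynomial in $Y'$ at $\mathrm{cl}_\varrho(u_t)$ instead of $u_t$. For $\phi\in\mathcal A$, Doob's inequality shows that this changes $\zeta'$ with probability at most $N^{-1}$. Step 2 and (5.8) therefore give property 2.

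The clipped cubic has derivative $\lessapprox N$ everywhere. Hence, for every $\phi$ and every sample,
$$\|D\Psi(\phi)z-z\|_{H^{1/2}}\lessapprox N^{1/2}\cdot N^{-2}\cdot N\,\|z\|_{L^2}.$$
This gives property 1. ∎

## 6. Counting estimates and random operators

### 6.1. Lattice point counting

**Lemma 6.1.** *Let $n\in\mathbb Z^3$ and let $J$ be an interval of length $\lambda\ge1$. The number of $k$ with $\langle k\rangle\sim A$, $\langle n-k\rangle\sim B$ and $\langle k\rangle\pm\langle n-k\rangle\in J$ is*
$$\lesssim\lambda AB\min(A,B)\langle n\rangle^{-1}.$$
*For the plus sign it is also $\lesssim\lambda\min(A,B)^2$.*

*Proof.* Assume that $A\le B$, so that $B\lesssim A+|n|$. Surround each lattice point by a unit cube and estimate the volume. The case $n=0$ is immediate.

Otherwise, use the coordinates $r=|\xi|\lesssim A$ and $s=|n-\xi|\lesssim B$. The volume element is $2\pi rs|n|^{-1}dr\,ds$, and $|r-s|\le|n|$. The constraint confines $r\pm s$ to an interval of length $O(\lambda)$. The admissible area is therefore $O(\lambda A)$, and for the plus sign it is $O(\lambda\min(A,|n|))$. ∎

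If $\theta$ is supported in $[0,1]$, then $\sum_j\sup_{[j,j+1]}|\widehat\theta|^2\lesssim\|\theta\|_{L^2}^2$. So Lemma 6.1 implies, for $i=1,2$ and all choices of signs,
$$\sum_{|k|\lesssim N}\frac{|\widehat\theta(\pm\langle k\rangle\pm\langle n-k\rangle)|^2}{\langle k\rangle^2\langle n-k\rangle^i}\lessapprox\frac{\|\theta\|_{L^2}^2}{\langle n\rangle^i}.\tag{6.1}$$

### 6.2. Estimates at a fixed time

From now on, estimates for random quantities hold in $L^p(\nu_N)$. Let $\mathbf u^0(t)=S(t)\mathbf u$, with position component $u^0(t)$, and set $c_{N,e}=\mathbb E\langle q(\boldsymbol\zeta),e\rangle$. By Lemma 5.2 and (5.2),
$$\mathbb E|\widehat\zeta(k)|^2\lessapprox\langle k\rangle^{-2},\qquad|\mathbb EV(u^0(t))|\lessapprox1\ \text{ when }\mathbf u=\boldsymbol\zeta.\tag{6.2}$$

**Lemma 6.2.** *Estimate (3.4) holds. Moreover, uniformly in $t$, $K$, $n$ and basic observables $f$,*
$$\|P_Ku^{0,\pm}(t)\|_{L^\infty}+\|\langle\nabla\rangle^{-1}e^{it\langle\nabla\rangle}P_KF(\phi)\|_{L^\infty}\lessapprox K^{1/2},$$
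$$|\widehat{F(\phi)}(n)|+|f(\mathbf u)|+\Big|\int V(u^0(t))\Big|\lessapprox1.$$

*Proof.* We compute $\mathcal N$ and apply Lemma 5.2 or (5.4). Odd polynomials in $\boldsymbol\zeta$ have mean zero.

The mean first derivative of $\widehat F(n)$ is $\mathbb EV(\zeta)\,\widehat h_1(n)$, and its third derivative is $6\,\widehat{h_1h_2h_3}(n)$. Thus $\mathcal N(\widehat F(n))\lessapprox1$ by (6.2) and (2.1). Clearly $\mathcal N(\widehat{u^\pm}(n))\lesssim\langle n\rangle^{-1}$, and the linear observables have $\mathcal N\lesssim1$.

The quadratic expressions have mean $\lessapprox1$. Their second derivatives have Hilbert–Schmidt norm $O(1)$, by (2.1). Finally, in (3.4) the difference has mean zero, and its second derivative has squared norm $\lesssim\sum_{|k|\gtrsim K}\langle k\rangle^{-4}\lesssim K^{-1}$. ∎

### 6.3. The operators along the free flow

Define $\mathfrak b^0$ and $\mathfrak r_M^0$ by replacing $\mathbf u(t)$ with $\mathbf u^0(t)$. We may assume that $M^2\le N$.

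**Lemma 6.3.** *For $N^{-C}\le h\le1$,*
$$\Big\|\int_0^h\mathfrak b^0\Big\|\lessapprox h^{1/2},\qquad\Big\|\int_0^h(\mathfrak b^0-\mathfrak r^0_M)\Big\|_{>M^2}\lessapprox(h/M)^{1/2}.$$

*Proof.* Both integrals are even quadratic polynomials in $\mathbf u$, with values in a space of bilinear forms. By Lemma 5.2, it suffices to bound their means and their second derivatives.

By (6.2), the mean of $\mathfrak b^0(t)$ has norm $\lessapprox1$, and norm $\lessapprox M^{-2}$ on frequencies above $M^2$. On those frequencies, translation invariance and (6.2) give $\mathbb E|\widehat y(n)|^2\lessapprox M^{-6}\|W\|^2$ for $|n|_\infty\le M$. So the mean of $\mathfrak r_M^0(t)$ has norm $\lessapprox M^{-3}$.

The second derivative of $\int_0^h\mathfrak b^0$ is $6\int_0^h\!\int h_1h_2wz$, where all four factors are free waves. Split each factor into half-waves, with signs $\sigma_1,\dots,\sigma_4$. Localize their frequencies $a,b,k,l$ to dyadic sizes $A,B,K,K'$. Normalizing $W$ and $Z$ in $\ell^2$, we obtain a chaos as in (T3), with
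$$|\mathsf T_{abkl}|\lesssim\frac{\mathbf 1_{a+b+k+l=0}}{AB(KK')^{1/2}}\cdot\frac h{1+h|\Omega|},\qquad\Omega=\sigma_1\langle a\rangle+\sigma_2\langle b\rangle+\sigma_3\langle k\rangle+\sigma_4\langle l\rangle.$$
At the cost of a logarithm, we may restrict $\Omega$ to an interval of length $1/h$ and replace the last factor by $h$.

Subtracting $\mathfrak r_M^0$ multiplies $\mathsf T$ by $1-\mathbf 1_{\mathsf R_1}-\mathbf 1_{\mathsf R_2}$, where
$$\begin{aligned}\mathsf R_1&=\{\sigma_1=-\sigma_3,\ \sigma_2=-\sigma_4,\ |a+k|_\infty\le M\},\\ \mathsf R_2&=\{\sigma_1=-\sigma_4,\ \sigma_2=-\sigma_3,\ |a+l|_\infty\le M\}.\end{aligned}$$

*The grouping $kab\to l$.* The squared norm is $\sup_l\sum_{k,a,b}|\mathsf T|^2$. For fixed $k$ and $l$, Lemma 6.1 gives $\sum_{a,b}(AB)^{-2}\lesssim h^{-1}\langle k+l\rangle^{-2}$ on the support of $\mathsf T$. By (2.1), the squared norm is $\lessapprox h/K'$. Likewise the grouping $k\to abl$ has squared norm $\lessapprox h/K$. These bounds suffice for both claims.

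*The grouping $ka\to bl$.* This operator is block diagonal in $n=a+k$. By Schur's test, each block has squared norm $\lesssim h^2\rho\rho'$. Here $\rho$ is $(A^2K)^{-1}$ times the largest number of pairs $(a,k)$ compatible with a given pair $(b,l)$, and $\rho'$ is defined symmetrically.

Trivially $\rho,\rho'\lesssim1$, which proves the first claim. Lemma 6.1 also gives
$$\rho\lesssim(h\langle n\rangle)^{-1},\qquad\rho\lesssim(hK)^{-1}\ \text{ if }\sigma_1=\sigma_3,\qquad\rho'\lesssim(hK')^{-1}\ \text{ if }\sigma_2=\sigma_4.$$
In the second claim $K,K'>M^2$. So the part of $\mathsf T$ outside $\mathsf R_1$ has squared norm $\lesssim h/M$.

Inside $\mathsf R_1$, the multiplier is supported on $\mathsf R_1\cap\mathsf R_2$. There each row and each column has $O(M^3)$ entries, of size $O(hM^{-6})$. The norm of this part is $O(hM^{-3})$.

The grouping $kb\to al$ is symmetric, with $\mathsf R_2$ in place of $\mathsf R_1$. ∎

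### 6.4. The nonlinear correction

Let $G(t;\mathbf u)$ be the function
$$u^0(t)\cdot\langle\nabla\rangle^{-1}\sin(t\langle\nabla\rangle)F(\phi)$$
minus its spatial mean. It is a quartic polynomial in $\mathbf u$.

**Lemma 6.4.** *For $h\le1$, the bilinear form $(W,Z)\mapsto\int_0^h\!\int G\,wz$ on free waves has norm $\lessapprox h^{1/2}$.*

*Proof. Step 1: One Fourier mode.* For $n\neq0$ and $\theta$ supported in $[0,1]$, we show that
$$\mathcal N\Big(\int\theta(t)\widehat G(t,n)\,dt\Big)\lessapprox\langle n\rangle^{-1}\|\theta\|_{L^2}.\tag{6.3}$$
The integral is a sum of polynomials
$$g=\sum_ka_k\,\widehat{u^\pm}(k)\,\widehat F(n-k),\qquad|a_k|\lesssim\langle n-k\rangle^{-1}|\widehat\theta(\pm\langle k\rangle\pm\langle n-k\rangle)|.$$
By (6.1), (2.1) and Cauchy–Schwarz,
$$\Sigma_1:=\Big(\sum_k|a_k|^2\langle k\rangle^{-2}\Big)^{1/2}\lessapprox\frac{\|\theta\|_{L^2}}{\langle n\rangle},\qquad\Sigma_2:=\sum_k|a_k|\langle k\rangle^{-2}\lessapprox\frac{\|\theta\|_{L^2}}{\langle n\rangle^{1/2}}.$$

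The mean of $g(\boldsymbol\zeta)$ vanishes because $n\ne0$. The means of its odd derivatives vanish by parity. Its fourth derivative is a sum of four terms of the form $6\sum_ka_k\widehat{h_1^\pm}(k)\,\widehat{h_2h_3h_4}(n-k)$, each of norm $\lessapprox\Sigma_1$. Its mean second derivative is
$$\mathbb EV(\zeta)\sum_ka_k\Big(\widehat{h_1^\pm}(k)\widehat h_2(n-k)+\widehat{h_2^\pm}(k)\widehat h_1(n-k)\Big)+3\Big(\sum_ka_k\mathbb E|\widehat\zeta(k)|^2\Big)\widehat{h_1h_2}(n).$$
By (6.2) and (2.1), this has norm $\lessapprox\Sigma_1+\langle n\rangle^{-1/2}\Sigma_2$. This proves (6.3).

*Step 2: Localization near the cone.* By symmetry and dyadic decomposition, we may assume that $w$ is a half-wave of sign $\sigma$ and frequency $K$, and that $z$ has frequency $K'\le K$. The space-time frequencies $(\lambda,n)$ of $wz$ then satisfy $|n|_\infty\le2K$ and $|\lambda-\sigma\langle n\rangle|\le4K'$.

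Let $\psi(t)=K'\psi_0(K't)$, where $\psi_0$ is a Schwartz function with $\int\psi_0(t)e^{it\lambda}dt=1$ for $|\lambda|\le4$. Then $\int_0^h\!\int Gwz=\int_{\mathbb R}\int G^\sharp wz$, where
$$G^\sharp(t,x)=\sum_{0<|n|_\infty\le2K}e^{in\cdot x}\int_0^h\psi(t-s)e^{-i\sigma(t-s)\langle n\rangle}\widehat G(s,n)\,ds.$$
By (5.4) and (6.3),
$$\|G^\sharp(t)\|_{L^\infty}\lessapprox K^{1/2}\|\psi(t-\cdot)\|_{L^2([0,h])}.$$
The integral in $t$ of the last norm is $O(h^{1/2})$ if $hK'\le1$, and $O(hK'^{1/2})$ otherwise. In both cases it is $O((hK')^{1/2})$. Since $\|w(t)\|_{L^2}\|z(t)\|_{L^2}\lesssim(KK')^{-1/2}\|W\|\|Z\|$, the lemma follows. ∎

### 6.5. Proof of Proposition 3.2

Differentiate in $s$ the square of the position component of $S(t-s)\mathbf u(s)$. This shows that, up to a function of $t$ alone,
$$V(u(t))-V(u^0(t))=-6\int_0^tG(t-s;\mathbf u(s))\,ds.$$
Each $\mathbf u(s)$ has law $\nu_N$. So Lemma 6.4 and Minkowski's inequality show that this term contributes $\lessapprox h^{3/2}$ to $\int_0^h(\mathfrak b-\mathfrak b^0)$. By Lemma 6.2, the spatial means contribute $\lessapprox h$, and $\lessapprox hM^{-2}$ on frequencies above $M^2$.

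Similarly, Duhamel's formula, invariance and Lemma 6.2 give
$$\|P_K(u^\pm-u^{0,\pm})(t)\|_{L^\infty}\lessapprox tK^{1/2}.$$
By (3.1), it follows that $\|\int_0^h(\mathfrak r_M-\mathfrak r_M^0)\|_{>M^2}\lessapprox h^2$.

We combine these bounds with Lemma 6.3 and translate in time. For every interval $I\subset[0,1]$ of length $h\ge N^{-C}$,
$$\Big\|\int_I\mathfrak b\Big\|\lessapprox h^{1/2},\qquad\Big\|\int_I(\mathfrak b-\mathfrak r_M)\Big\|_{>M^2}\lessapprox(h/M)^{1/2}+h^{3/2}.$$
If $h\le M^{-1/2}$, the last bound is $\lesssim(h/M)^{1/2}$. Otherwise, split $I$ into $O(hM^{1/2})$ intervals of length $\sim M^{-1/2}$, which gives the bound $hM^{-1/4}$.

Thus (3.3) holds in $L^p(\nu_N)$ for each such interval. By Lemma 6.2 and invariance, so does (3.2) for each fixed time. A union bound gives these estimates simultaneously for all times and endpoints in a grid of mesh $N^{-C}$, outside a set of measure $N^{-10}$. We let $\mathrm{Reg}_N$ be the complement of this set.

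On $\mathrm{Reg}_N$ the energy is polynomially bounded in $N$, and $U_N\ge-CN^2$. By conservation of energy, all quantities in (3.2) are Lipschitz in time, with constants polynomial in $N$. If the mesh is fine enough, (3.2) therefore extends to all times.

Finally, (3.1) and (3.2) give $\|\mathfrak b(t)\|+\|\mathfrak r_M(t)\|_{>M^2}\lessapprox N$. This bound handles intervals shorter than the mesh, and so (3.3) extends to all intervals. ∎

## References

[AS] Z. Ammari, V. Sohinger, *Gibbs measures as unique KMS equilibrium states of nonlinear Hamiltonian PDEs*, Rev. Mat. Iberoam. 39 (2023).

[AW] R. Adamczak, P. Wolff, *Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order*, Probab. Theory Related Fields 162 (2015).

[BB] J. Bourgain, A. Bulut, *Invariant Gibbs measure evolution for the radial nonlinear wave equation on the 3d ball*, J. Funct. Anal. 266 (2014).

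[BD] M. Boué, P. Dupuis, *A variational representation for certain functionals of Brownian motion*, Ann. Probab. 26 (1998).

[BDNY] B. Bringmann, Y. Deng, A. R. Nahmod, H. Yue, *Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation*, Invent. Math. 236 (2024); arXiv:2205.03893.

[BG] N. Barashkov, M. Gubinelli, *A variational method for $\Phi^4_3$*, Duke Math. J. 169 (2020).

[BLNH] A. S. Bandeira, K. Lucca, P. Nizić-Nikolac, R. van Handel, *Matrix chaos inequalities and chaos of combinatorial type*, arXiv:2412.18468.

[Bo] J. Bourgain, *Periodic nonlinear Schrödinger equation and invariant measures*, Comm. Math. Phys. 166 (1994).

[Br] B. Bringmann, *Invariant Gibbs measures for the three-dimensional wave equation with a Hartree nonlinearity II: dynamics*, J. Eur. Math. Soc. 26 (2024).

[CK] M. Christ, A. Kiselev, *Maximal functions associated to filtrations*, J. Funct. Anal. 179 (2001).

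[DNY] Y. Deng, A. R. Nahmod, H. Yue, *Random tensors, propagation of randomness, and nonlinear dispersive equations*, Invent. Math. 228 (2022).

[dPG] V. de la Peña, E. Giné, *Decoupling: From Dependence to Independence*, Springer, 1999.

[FP] C. Foias, G. Prodi, *Sur le comportement global des solutions non-stationnaires des équations de Navier–Stokes en dimension 2*, Rend. Sem. Mat. Univ. Padova 39 (1967).

[GJ] J. Glimm, A. Jaffe, *Positivity of the $\phi^4_3$ Hamiltonian*, Fortschr. Phys. 21 (1973).

[GKO] M. Gubinelli, H. Koch, T. Oh, *Paracontrolled approach to the three-dimensional stochastic nonlinear wave equation with quadratic nonlinearity*, J. Eur. Math. Soc. 26 (2024).

[GV] G. Gallavotti, E. Verboven, *On the classical KMS boundary condition*, Nuovo Cimento B 28 (1975).

[HP] U. Haagerup, G. Pisier, *Bounded linear operators between $C^*$-algebras*, Duke Math. J. 71 (1993).

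[Ka] C. Kaneshiro, *A new proof of the abstract random tensor estimate by Deng, Nahmod, and Yue*, arXiv:2512.02250.

[KT] H. Koch, N. Tzvetkov, *On the local well-posedness of the Benjamin–Ono equation in $H^s(\mathbb R)$*, Int. Math. Res. Not. (2003).

[Li] R. Liu, *Weak universality of global dynamics for the fractional hyperbolic $\Phi^4_3$-model*, arXiv:2610.15135.

[LOTT] P. Linares, F. Otto, M. Tempelmayr, P. Tsatsoulis, *A diagram-free approach to the stochastic estimates in regularity structures*, Invent. Math. 237 (2024).

[NZZ] P. T. Nam, R. Zhu, X. Zhu, *Dynamical classical-field limit of bosonic Gibbs states: renormalized Hartree NLS correlations in 2D and 3D*, arXiv:2608.26477.

[P] G. Pisier, *Probabilistic methods in the geometry of Banach spaces*, Lecture Notes in Math. 1206, Springer, 1986.

[Sh] Y. Shenfeld, *Exact renormalization groups and transportation of measures*, arXiv:2205.01642.

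[St] R. Strichartz, *Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations*, Duke Math. J. 44 (1977).

[Ü] A. S. Üstünel, *Variational calculation of Laplace transforms via entropy on Wiener space and applications*, J. Funct. Anal. 267 (2014).

[Y] L. C. Young, *An inequality of the Hölder type, connected with Stieltjes integration*, Acta Math. 67 (1936).
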